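\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{lastremark}{Final remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ua}{\mathbf{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\et}{\quad\mbox{and}\quad}

\begin{document}

\title[The Wirsing--Schmidt conjecture in prescribed degree]
{Failure of the Wirsing--Schmidt conjecture in each prescribed degree $n\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J04; Secondary 11J06, 11J13}
\keywords{Approximation by algebraic numbers, Wirsing's problem,
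prescribed degree, Lagrange constant.}

\begin{abstract}
For a transcendental real number $\xi$, let $\nu_n(\xi)$ denote the
lower limit of $H(\gamma)^{n+1}|\xi-\gamma|$ over the algebraic numbers
$\gamma$ of degree exactly $n$. This quantity is finite for $n=1$ by
Dirichlet's theorem, and for $n=2$ by Schleischitz's refinement of a
theorem of Davenport and Schmidt. Bugeaud asked whether it is finite
for all $n$. This is the form taken by the Wirsing--Schmidt conjecture
when the degree is prescribed. We show that the answer is negative
for each $n\ge 3$, and in particular for cubic numbers. In fact, one
number $\xi$ has $\nu_n(\xi)=\infty$ for all odd $n\ge 3$ at once, and
another has this property for all even $n\ge 4$.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with an analogue in higher degree of the Lagrange
constant of a real number. The \emph{height} $H(\gamma)$ of an algebraic
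number $\gamma$ is the largest absolute value of the coefficients of its
minimal polynomial in $\bZ[T]$. For a transcendental real number $\xi$
and an integer $n\ge1$, put
\[
 \nu_n(\xi)=\liminf_{H(\gamma)\to\infty} H(\gamma)^{n+1}\,|\xi-\gamma|,
\]
where $\gamma$ runs through the complex algebraic numbers of degree
exactly $n$. When $0<\xi<1$, the number $\nu_1(\xi)$ is the Lagrange
constant of $\xi$, and so it is at most $1/\sqrt5$.

Wirsing \cite{Wi} asked whether each transcendental real number can be
approximated with any exponent smaller than $n+1$ by algebraic numbers
of degree at most $n$. Schmidt \cite[p.~258]{Sm} conjectured that one can
even solve $|\xi-\gamma|\le c(\xi,n)H(\gamma)^{-n-1}$ infinitely often.
Davenport and Schmidt \cite{DS} proved this for $n=2$, and Po\"els
\cite{Po} obtained any exponent smaller than $1+n/(2-\log2)$ for all
$n\ge2$. Approximation by numbers of degree exactly $n$ was taken up by
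Bugeaud and Teuli\'e \cite{BT}. Problem 23 of Bugeaud's book
\cite[\S10.2]{Bu} asks whether the conjecture holds under this
restriction, which would make $\nu_n(\xi)$ finite. Schleischitz gave a
positive answer for $n=2$ \cite[Thm.~1.1]{Sa} and improved the known
exponents for $3\le n\le7$ in \cite{Sb}, where the problem is recorded as
open for each $n\ge3$. Our main result, Theorem \ref{thm:main}, answers
it negatively in all these degrees. We construct transcendental real
numbers $\xi$ and $\eta$ with
\[
 \nu_3(\xi)=\nu_5(\xi)=\nu_7(\xi)=\cdots=\infty
 \et
 \nu_4(\eta)=\nu_6(\eta)=\cdots=\infty.
\]
These numbers have very good quadratic approximations, so they are not
counterexamples to the conjecture for degree at most $n$. Nor do we
show that the exponent $n+1$ can be lowered.

The closest precedent is Roy's theorem \cite{Ra} that some of his
extremal numbers are poorly approximated by cubic algebraic integers.
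Our starting point is his later study \cite[\S\S4--5]{Rb} of extremal
numbers. There, the best quadratic approximations to an extremal number
are fixed points of matrices built by a Fibonacci recurrence, their
conjugates accumulate at images of that number under a rational matrix,
and congruences force certain quotients of these matrices into
$\SL_2(\bZ)$. We borrow all three ideas, and apply them to products
$W^k\Lambda$ like those behind the Sturmian continued fractions of
\cite{BL}. We also use quadratic numbers which are close to their
conjugates, as Bugeaud does in \cite{Bv}. The new feature is that
$\Lambda$ carries a free parameter. By varying it, we prescribe the
continued fraction of a quadratic number at places far beyond those
which a direct choice of its coefficients would control.

In Section 2, we consider quadratic polynomials $Q$ and $R$ with
resultant $\pm1$, and give conditions under which a root of $R$ stays away
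from the algebraic numbers of degree $n$. For even $n$, they are easy to
meet, thanks to the polynomial $Q^{n/2}$. For odd $n$, they require that
some plane lattice has a very special shape, and this has to be
arranged already when $Q$ is chosen. Section 3 studies these lattices.
In Section 4, we construct polynomials $R$ from $Q$ and compute the limits
of their lattices. Section 5 shows how to prescribe those limits, and
Section 6 concludes by iterating the construction.

\section{Linked quadratic polynomials}

The norm $\|\cdot\|$ of a vector or of a polynomial is the largest
absolute value of its coefficients. For $a\in\bR$, we denote by $\vec a$
the column with entries $a$ and $1$. Points of $\bZ^2$ are written as
rows and identified with polynomials of degree at most $1$, so that
$L\vec a=L(a)$. A lattice of $\bR^2$ is thus a set $\bZ^2g$ with
$g\in\GL_2(\bR)$. We write its points as $(u,z)$.

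\begin{definition}
A \emph{marked polynomial} is an irreducible $Q\in\bZ[T]$ of degree $2$
whose roots lie in $(0,1)$, together with an ordering $(\alpha,\alpha')$
of these roots. We denote by $X(Q)$ the absolute value of its leading
coefficient, and put
\[
 A(Q)=|\alpha-\alpha'|^{-1},\quad D(Q)=X(Q)/A(Q),\quad
 \cL(Q,t)=\bZ^2\big(t\,\vec\alpha,\ A(Q)t^{-1}\vec\alpha'\big)
\]
for $t>0$. Two quadratic polynomials of $\bZ[T]$ are \emph{linked} if
their resultant is $\pm1$.
\end{definition}

Thus $D(Q)^2$ is the discriminant of $Q$, and $\cL(Q,t)$ is a lattice of
covolume $1$. Linked polynomials are primitive. In this section, we fix
linked marked polynomials $Q$ and $R$ with roots $(\alpha,\alpha')$ and
$(\beta,\beta')$. We put $X=X(Q)$, $Y=X(R)$ and $G=|Q(\beta')|$, so that
\begin{equation}\label{eq:res}
 Y^2\,G\,|Q(\beta)|=1.
\end{equation}

\begin{lemma}\label{lem:div}
Let $n\ge3$ and $P\in\bZ[T]_{\le n}$. If $n=2j+1$, then $P=Q^jL+RS$ with
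$L\in\bZ[T]_{\le1}$ and $S\in\bZ[T]$. If $n$ is even, then
$P(\beta)=Q(\beta)^{n/2}(p+qY\beta)$ with $p,q\in\bZ$.
\end{lemma}

\begin{proof}
As the Sylvester matrix of $Q$ and $R$ is unimodular, the equality
$\bZ[T]_{\le m}=Q\,\bZ[T]_{\le m-2}+R\,\bZ[T]_{\le m-2}$ holds for $m=3$,
and so for each $m\ge3$. By iteration, this proves the first assertion.
For even $n$, it gives $P(\beta)=Q(\beta)^{n/2}\rho$ with
$\rho=F(\beta)/Q(\beta)$ and $F\in\bZ[T]_{\le2}$. Applying the case $m=3$
to $F$ and $TF$, we see that $\rho$ and $\rho\beta$ lie in $\bZ+\bZ\beta$.
So $\rho=p+r\beta$ with $p,r\in\bZ$ and $r\beta^2\in\bZ+\bZ\beta$. Since
$R$ is primitive, $Y$ divides $r$.
\end{proof}

For the rest of the section, we fix $n\ge3$ and a real number $B$ with
\begin{equation}\label{eq:hyp}
 8A(Q)\le B\le X,\quad Y\ge X^{2n^2},\quad |\alpha-\beta|\le\frac1{4B},
 \quad \frac1{2B}\le|\beta-\beta'|\le\frac2B.
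\end{equation}
We assume that $B$ is large enough in terms of $n$, and the implied
constants depend only on $n$. We have $|\alpha-\beta'|\asymp 1/B$ and
$|\alpha'-\beta|\asymp|\alpha'-\beta'|\asymp1/A(Q)$. Together with
\eqref{eq:res}, this yields
\begin{equation}\label{eq:G}
 G\asymp \frac{D(Q)}{B},\qquad D(R)\asymp\frac YB,\qquad
 |\alpha-\beta|\asymp\frac{A(Q)^2B}{X^2Y^2}\le\frac{X}{Y^2}.
\end{equation}
We also fix $\gamma\in\bC$ of degree $n$ and height $H\ge X^3$, with minimal
polynomial $P$, and put
\[
 \Delta=H^{n+1}|\beta-\gamma|,\quad y=H/Y,\quad
 U=Y^n|P(\beta)|,\quad Z=B\,|P(\beta')|/Y.
\]
Our goal is to bound $\Delta$ from below.

\begin{lemma}\label{lem:basic}
If $\Delta\le B$, then we have
\begin{equation}\label{eq:basic}
 Z\ll y,\qquad \Delta\gg\frac{y^{n+1}U}{Z+y/B}\gg y^nU
 \et U\ll X^{n^2+1}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|\beta-\gamma|\le1/(4B)$ and so $|\beta'-\gamma|\asymp1/B$. Write
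$P=(T-\gamma)P_1$. Then $\|P_1\|\ll H$, thus
$YZ\asymp|P_1(\beta')|\ll H$ and $|P_1(\beta)|\ll YZ+H/B$. Since
$|\beta-\gamma|=|P(\beta)/P_1(\beta)|$, this proves all but the last
estimate.

The resultant of $P$ and $Q$ being a non-zero integer, we have
$1\le X^n|P(\alpha)P(\alpha')|$ and so $|\alpha-\gamma|\gg X^{-n}H^{-2}$.
If $y<X^{-n}$, then \eqref{eq:G} gives $|\alpha-\beta|\ll X^{1-2n}H^{-2}$
and we obtain $\Delta\gg X^{-n}H^{n-1}\ge B^3$, against the hypothesis.
Thus $y\ge X^{-n}$ and $U\ll By^{-n}\le X^{n^2+1}$.
\end{proof}

\begin{definition}\label{def:good}
A lattice $\cL$ of $\bR^2$ is \emph{$(n,B)$-good} if
\begin{itemize}
\item[1)] it has a primitive point $(u_0,z_0)$ with
$B^{-2/3}<|u_0|<B^{-1/3}$ and $|z_0|<B^{-2n^2}$,
\item[2)] $\inf\{\,|u|\,|z|^n\,;\ (u,z)\in\cL,\ |z|\ge1\,\}>B^{1/3}$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:odd}
Suppose that $n=2j+1$ and that $\cL(R,t)$ is $(n,B)$-good for
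$t=B^{j+1}D(Q)^{-j}D(R)$. Then $\Delta\gg B^{1/3}$.
\end{proposition}

\begin{proof}
We may assume that $\Delta\le B$. Write $P=Q^jL+RS$ as in Lemma
\ref{lem:div}. As $P$ is irreducible of degree $n\ge3$, both $L$ and $S$
are non-zero. Let $(u,z)=(tL(\beta),A(R)L(\beta')/t)\in\cL(R,t)$. By
\eqref{eq:G} we have $t\asymp Y/G^j$, and so \eqref{eq:res} gives
$|u|\asymp U$ and $|z|\asymp Z$. From
$\|L\|\ll B|L(\beta)|+B|L(\beta')|$ and $X/B^2\ll G\le X$, we deduce that
\[
 \|Q^jL\|\ll X^nU/Y+B^{n-1}YZ\ll 1+B^{n-1}YZ.
\]
Since $\|RS\|\ge Y$, it follows that
\begin{equation}\label{eq:ylow}
 1\ll y+B^{n-1}|z|.
\end{equation}
In view of \eqref{eq:basic}, this implies that $y\gg B^{-n}$ and
$|u|\ll B^{n^2+1}$.

Let $(u_0,z_0)$ be as in Definition \ref{def:good}. If $(u,z)$ is not a
multiple of this point, then $1\le|u_0z|+|z_0u|$. As
$|z_0u|\ll B^{1-n^2}$, we get $|z|\ge1$ and so
$\Delta\gg y^nU\gg|u|\,|z|^n>B^{1/3}$.

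Otherwise, $(u,z)=m(u_0,z_0)$ for an integer $m\ne0$, and
\eqref{eq:basic} gives
\[
 \Delta\gg\min\big\{\,y^{n+1}|u_0/z_0|,\ y^nB\,|mu_0|\,\big\}.
\]
The first term is $\gg B^{n^2-n-1}\ge B$. By \eqref{eq:ylow}, we have
$y\gg1$ or $|m|\gg B^{2n^2-n}$. In both cases, the second term is
$\gg B^{1/3}$.
\end{proof}

\begin{proposition}\label{prop:even}
Suppose that $n$ is even, that $1\le G^n\le B$, and that
\begin{equation}\label{eq:dio}
 \dist(qY\beta,\bZ)\ge 1/(4q^4)\quad\text{for each integer } q\ge1.
\end{equation}
Then $\Delta\gg G$.
\end{proposition}

\begin{proof}
Assume again that $\Delta\le B$, and put $F=G^{n/2}$. With $p$ and $q$ as
in Lemma \ref{lem:div}, we have
\[
 |p+qY\beta|=FU\ll X^{n^2+2}\et Z=BF\,|p+qY\beta'|/Y.
\]
If $q\ne0$, then $|p+qY\beta'|\gg|q|Y/B$ by \eqref{eq:hyp}, thus
$Z\gg F|q|$ and $\Delta\gg Z^nU\gg F^{n-1}|q|^{n-4}\ge G$.

If $q=0$, then $1\le|p|\ll X^{n^2+2}$ and so $Z\ll1/B$. Moreover
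$P-pQ^{n/2}$ is a non-zero multiple of $R$ in $\bZ[T]$, so its norm is at
least $Y$. This forces $y\gg1$, and \eqref{eq:basic} yields
$\Delta\gg BU\ge B/F\ge G$.
\end{proof}

\section{Good lattices}

From now on, whenever we speak of $(n,B)$-good lattices, it is understood
that $n\ge3$ is odd and that $B\ge2^{12}$. The second condition of
Definition \ref{def:good} is not open. The next lemma is our substitute
for openness.

\begin{lemma}\label{lem:semi}
Suppose that $g_k\to g$ in $\GL_2(\bR)$ and that $\bZ^2g$ is $(n,B)$-good.
Let $\ua_k$ denote the first column of $g_k$. Suppose that no subsequence
of indices $k$ carries points $L_k\in\bZ^2$ with $\|L_k\|\to\infty$ and
$|L_k\ua_k|\ll\|L_k\|^{-n}$. Then $\bZ^2g_k$ is $(n,B)$-good for each large
$k$.
\end{lemma}

\begin{proof}
Condition 1) clearly persists. Choose $K$ strictly between $B^{1/3}$ and
the infimum in 2) for $\bZ^2g$. Suppose that, for infinitely many $k$,
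some point $(u,z)=L_kg_k$ has $|z|\ge1$ and $|u|\,|z|^n\le K$. Then
$|u|\le K$, so $\|L_k\|\ll|z|$ and $|L_k\ua_k|\ll\|L_k\|^{-n}$. Hence $L_k$
is bounded, and so constant along a subsequence. In the limit, we get a
point of $\bZ^2g$ which contradicts the choice of $K$.
\end{proof}

\begin{definition}
Put $\langle z\rangle=\max\{1,|z|\}$. Lattices $\cL_k$ \emph{converge
regularly} to a lattice $\cL=\bZ^2g$ if there exists $\kappa>0$ such that,
for large $k$, we can write $\cL_k=\bZ^2g_k$ with $g_k\to g$, and each
non-zero point of $\cL_k$ satisfies
\begin{equation}\label{eq:reg}
 |u|\,\langle z\rangle^2\ge\kappa.
\end{equation}
\end{definition}

The non-zero points of $\cL$ then satisfy \eqref{eq:reg} as well. Most
shears preserve a weak form of this inequality.

\begin{lemma}\label{lem:shear}
Let $\cL$ be a lattice whose non-zero points satisfy \eqref{eq:reg}, let
$0<\ell\le\ell_0$ and let $0<\epsilon\le\kappa/2$. The numbers
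$\sigma\in[-\ell,\ell]$ for which $|u+\sigma z|<\epsilon\langle
z\rangle^{-5/2}$ for some non-zero $(u,z)\in\cL$ form a set of measure
$\ll\epsilon\ell$, the implied constant depending only on $\kappa$ and
$\ell_0$.
\end{lemma}

\begin{proof}
A point which contributes has $|u+\sigma z|<|u|/2$, thus
$|u|\le2\ell|z|$ and $|z|\ge\min\{1,\kappa/(2\ell_0)\}$. Consider those
with $V\le|z|<2V$, for some $V\in2^{\bZ}$. Their first coordinates lie in
$[-4\ell V,4\ell V]$ and, by \eqref{eq:reg}, they are at distance at
least $\kappa\langle4V\rangle^{-2}$ from each other and from $0$. So there
are $\ll\ell V\langle V\rangle^2$ of them. Each one contributes an
interval of length at most $2\epsilon V^{-1}\langle V\rangle^{-5/2}$. We
conclude by summing $\epsilon\ell\langle V\rangle^{-1/2}$ over $V\gg1$.
\end{proof}

\begin{proposition}\label{prop:select}
Let $J\subset(0,\infty)$ be a compact interval. For each $i$ in a finite
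set, let $\cL_{i,k}$ converge regularly to $\cL_i$, and let
$h_{i,k}\colon J\to\GL_2(\bR)$ be continuous maps converging pointwise to
$h_i\colon J\to\GL_2(\bR)$. Suppose that the first column of $h_{i,k}(s)$
is proportional to ${}^t(1,\sigma_{i,k}s^{m_i})$, where $m_i$ is a non-zero
integer and the numbers $\sigma_{i,k}$ are bounded. Given pairs
$(n_i,B_i)$, put
\begin{align*}
 E&=\{s\in J\,;\ \cL_ih_i(s)\text{ is $(n_i,B_i)$-good for each }i\},\\
 E_k&=\{s\in J\,;\ \cL_{i,k}h_{i,k}(s)\text{ is $(n_i,B_i)$-good for each }i\}.
\end{align*}
If $E$ has positive measure, then so has $E_k$ for infinitely many $k$.
\end{proposition}

\begin{proof}
For small $\epsilon>0$, let $F_k$ be the set of all $s\in J$ such that
$|u+\sigma_{i,k}s^{m_i}z|\ge\epsilon\langle z\rangle^{-5/2}$ for each $i$
and each non-zero $(u,z)\in\cL_{i,k}$. On $J$, the function
$\sigma_{i,k}s^{m_i}$ and its derivative have absolute value
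$\asymp|\sigma_{i,k}|$. So, by Lemma \ref{lem:shear}, the measure of
$J\setminus F_k$ is $O(\epsilon)$, uniformly for large $k$. Choose
$\epsilon$ so that it is at most half of the measure of $E$. Then the
points of $E$ which lie in infinitely many $F_k$ form a set of positive
measure. Since $n_i>5/2$, Lemma \ref{lem:semi} shows that each of these
points lies in infinitely many $E_k$. The conclusion follows.
\end{proof}

Finally, a large shear can turn a lattice into a good one.

\begin{lemma}\label{lem:horo}
Let $\cL$ be a lattice of covolume $1$ with no non-zero point on the axis
$z=0$. For any $(n,B)$, the numbers $\sigma$ for which
$\{(u+\sigma z,z)\,;\,(u,z)\in\cL\}$ is $(n,B)$-good meet both
$(0,\infty)$ and $(-\infty,0)$ in sets of positive measure.
\end{lemma}

\begin{proof}
As the convergents of an irrational number lie alternately on each side
of it, $\cL$ has a primitive point $(u_0,z_0)$ with $u_0>1$,
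$0<|z_0|<B^{-2n^2}$, and $z_0$ of any prescribed sign. Complete it to a
basis by $(u_1,z_1)$ with $u_0z_1-u_1z_0=1$, and put $v_i=u_i+\sigma z_i$.
We restrict $\sigma$ to the interval where $B^{-1/2}\le v_0\le2B^{-1/2}$.
There, $\sigma$ has the sign of $-z_0$, and
\[
 \zeta:=\frac{v_1}{v_0}=\frac{z_1}{z_0}-\frac1{z_0v_0}
\]
runs smoothly through an interval of length $>1$. Since
$\sum_{q\ge1}1/(2q^3)<1$, we have $\dist(q\zeta,\bZ)\ge1/(4q^3)$ for all
$q\ge1$, for a set of $\sigma$ of positive measure. Fix such a $\sigma$.

The point $(v_0,z_0)$ fulfills 1). To check 2), let
$(u,z)=p(v_0,z_0)+q(v_1,z_1)$ with $p,q\in\bZ$ and $|z|\ge1$. We may assume
that $|u|\le B$. Then $q=v_0z-z_0u$ with $|z_0u|\le v_0|z|/2$, so
$0<|q|\le3B^{-1/2}|z|$. Since $u=v_0(p+q\zeta)$, we get
$|u|\,|z|^n\ge|u|\,|z|^3\ge B/108>B^{1/3}$.
\end{proof}

\section{Sequences of successors}

In this section and the next, we fix a marked polynomial $Q$ with roots
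$(\alpha,\alpha')$. Implied constants may now depend on all the fixed data.

\begin{definition}
A \emph{sequence of successors} of $Q$ is a sequence of marked polynomials
$R_k$ linked with $Q$, with roots $(\beta_k,\beta_k')$, such that
\begin{itemize}
\item[1)] $X(R_k)\to\infty$, $\beta_k\to\alpha$, and $\beta_k'$ converges to
a point $b\in(0,1)\setminus\{\alpha,\alpha'\}$, called the \emph{limit root};
\item[2)] for each $c>0$ and each integer $e\ne0$, the lattices
$\cL(R_k,cD(R_k)^e)$ converge regularly to a lattice $\cL_{c,e}$ with no
non-zero point on the axis $z=0$.
\end{itemize}
\end{definition}

For such a sequence, \eqref{eq:res} gives
\begin{equation}\label{eq:succ}
 D(R_k)\asymp X(R_k)\et|\alpha-\beta_k|\asymp X(R_k)^{-2}.
\end{equation}

To each real $2\times2$ matrix $M$ we attach the polynomial
$F_M(T)=\det(\vec T,M\vec T)$. Its roots $a$ correspond to the eigenvectors
$\vec a$ of $M$, and its discriminant is $\mathrm{tr}(M)^2-4\det(M)$. If
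$F\in\bZ[T]_{\le2}$, the matrices $M$ with $F_M=F$ form a line
$\{\Lambda_0+xI\,;\,x\in\bR\}$ where $\Lambda_0$ has integer entries. We
call it the \emph{line of $F$}, and give it the measure $dx$.

\begin{definition}
A matrix $\Lambda\in\GL_2(\bR)$ is \emph{admissible} for $Q$ if $F_\Lambda$
is an irreducible quadratic polynomial of $\bZ[T]$ linked with $Q$, and if
$\Lambda^{-1}\vec\alpha'$ is proportional to $\vec b$ for some
$b=b(\Lambda)\in(0,1)\setminus\{\alpha\}$. We then put
\begin{equation}\label{eq:g}
 g_{c,e}(\Lambda)=\Lambda^e\Big(c\,\vec\alpha,\
   \frac{\det(\Lambda)^{-e}}{c\,|\alpha-b|}\,\vec b\Big).
\end{equation}
\end{definition}

If $F$ is linked with $Q$, neither $\vec\alpha$ nor $\vec\alpha'$ is an
eigenvector of the matrices in its line. So $b\ne\alpha'$, and $b$ is a
non-constant linear fractional function of $x$. In particular, when $F$ is
irreducible, the rational admissible matrices in its line provide values
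of $b$ which are dense in $(0,1)$.

\begin{proposition}\label{prop:limit}
Let $\Lambda$ be an admissible matrix with rational entries. Then $Q$ has a
sequence of successors with limit root $b(\Lambda)$ and with
$\cL_{c,e}=\bZ^2g_{c,e}(\Lambda)$ for all $c$ and $e$.
\end{proposition}

\begin{proof}
By the theory of Pell's equation, there exists $W\in\SL_2(\bZ)$ with
$W\vec\alpha=\varepsilon\vec\alpha$ and
$W\vec\alpha'=\varepsilon^{-1}\vec\alpha'$ for some $\varepsilon>1$. Put
\[
 W_k=W^{k!},\quad\theta_k=\varepsilon^{k!},\quad M_k=W_k\Lambda\et R_k=F_{M_k}.
\]
Modulo any fixed integer, we have $W_k\equiv I$ for large $k$. In
particular $M_k-\Lambda$ has integer entries and $R_k\in\bZ[T]$. We find
\[
 R_k(\alpha)=\det(W_k^{-1}\vec\alpha,\Lambda\vec\alpha)
 =\theta_k^{-1}F_\Lambda(\alpha)
 \et R_k(\alpha')=\theta_kF_\Lambda(\alpha'),
\]
so that $X(Q)^2R_k(\alpha)R_k(\alpha')=\pm1$.

The matrices $M_k/\theta_k$ converge to a matrix of rank one with image
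$\bR\vec\alpha$ and kernel $\bR\vec b$, where $b=b(\Lambda)$. Its trace is
non-zero because $b\ne\alpha$. Thus $R_k/\theta_k$ converges to a non-zero
multiple of $(T-\alpha)(T-b)$. Moreover, $\mathrm{tr}(M_k)$ has bounded
denominator and tends to $\pm\infty$, while $\det(M_k)=\det(\Lambda)\ne0$.
So the discriminant of $R_k$ is not a square for large $k$. Omitting the
first terms, we get marked polynomials linked with $Q$ which satisfy 1).
Let $\eta_k$ and $\eta_k'$ be the eigenvalues of $M_k$ at $\vec\beta_k$ and
$\vec\beta_k'$, and put $D_k=D(R_k)=|\eta_k-\eta_k'|$. For one fixed choice
of sign, we have $D_k/\eta_k\to\pm1$ and $D_k\eta_k'\to\pm\det(\Lambda)$.

Fix $c$ and $e$. The matrix $M_k^e\Lambda^{-e}$ is a product of matrices
$\Lambda^iW_k^{\pm1}\Lambda^{-i}$ with $|i|\le|e|$, and these belong to
$\SL_2(\bZ)$ for large $k$. Then $\bZ^2M_k^e=\bZ^2\Lambda^e$, and so
$\cL(R_k,cD_k^e)=\bZ^2g_k$ where
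\[
 g_k=\Lambda^e\Big(c\,(D_k/\eta_k)^e\,\vec\beta_k,\
   c^{-1}A(R_k)(D_k\eta_k')^{-e}\,\vec\beta_k'\Big)
 \longrightarrow\pm g_{c,e}(\Lambda).
\]
The second column of the limit is proportional to
$\Lambda^{e-1}\vec\alpha'$, so it has irrational slope, as required.

It remains to check \eqref{eq:reg}. Let $(u,z)=Lg_k$ with $L\ne0$, and put
$Y=X(R_k)$. Liouville's inequality gives
$|L\Lambda^e\vec\alpha|\gg\|L\|^{-1}$. By \eqref{eq:succ}, there is thus a
constant $c_1>0$ such that $|u|\gg\|L\|^{-1}$ when $\|L\|\le c_1Y$.
Otherwise, we note that $|uz|$ is a non-zero integer multiple of
$A(R_k)/Y$, and so $|u|\gg(Y\|L\|)^{-1}\gg\|L\|^{-2}$. The conclusion follows
since $\|L\|\ll\langle z\rangle$ when $|u|\le1$.
\end{proof}

Section 3 will provide real matrices $\Lambda$. To pass to rational ones,
Liouville's inequality just fails to suffice, and we need to count the
cases where it is almost sharp.

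\begin{lemma}\label{lem:conv}
Let $\Lambda_0$ be an integer matrix such that $F_{\Lambda_0}$ is an
irreducible quadratic polynomial linked with $Q$. Let $e$ and $n$ be
integers with $0<|e|\le(n-1)/2$, and put
$\ua(x)=(\Lambda_0+xI)^e\vec\alpha$. For almost all $x\in\bR$, no
subsequence of the convergents $x_k$ of $x$ carries points $L_k\in\bZ^2$
with $\|L_k\|\to\infty$ and $|L_k\ua(x_k)|\ll\|L_k\|^{-n}$.
\end{lemma}

\begin{proof}
Put $m=|e|$. For a non-zero $v\in\bZ^2$, let $f(v)$ be the determinant with
rows $v$ and $v\Lambda_0$. It is a non-zero integer because $\Lambda_0$ has
no rational eigenvalue. Call a reduced fraction $p/q$ \emph{exceptional} if
there is a non-zero $v\in\bZ^2$ such that
\[
 \|v\|\le q^{m+9/8},\quad|v\vec\alpha|\le q^{-m-7/8}
 \et\det(q\Lambda_0+pI)\mid f(v).
\]
We count those with $V\le q<2V$. The relevant numbers $v\vec\alpha$ are at
mutual distance $\gg V^{-m-9/8}$, so there are $\ll V^{1/4}$ points $v$.
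Each $f(v)$ has $\ll V^{1/4}$ divisors and, given $q$ and a divisor, there
are at most two values of $p$. This leaves $\ll V^{3/2}$ fractions. By the
Borel--Cantelli lemma, almost all $x$ have only finitely many exceptional
convergents.

Since $\vec\alpha$ is not an eigenvector of $\Lambda_0$, the slope of
$\ua(x)$ is a non-constant rational function of $x$. So, with
$\epsilon=1/(16n)$, almost all $x$ also satisfy
$|L\ua(x)|\gg\|L\|^{-1-\epsilon}$ for all non-zero $L\in\bZ^2$. Fix an
irrational $x$ with these two properties and with $\Lambda_0+xI$ invertible.

Suppose that points $L=L_k$ as in the statement exist, and write $x_k=p/q$.
Then
\[
 \|L\|^{-1-\epsilon}\ll|L\ua(x)|\ll\|L\|q^{-2}+\|L\|^{-3},
\]
and so $\|L\|\gg q^{1-\epsilon}$. Let $N$ be $q\Lambda_0+pI$ if $e>0$ and its
adjugate if $e<0$, and put $v=LN^m$. We have $\|v\|\ll q^m\|L\|$ and
$|v\vec\alpha|\ll q^m\|L\|^{-n}$. As $\|v\|\,|v\vec\alpha|\gg1$ and
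$n\ge2m+1$, this forces $\|L\|\ll q$. Therefore
\[
 \|v\|\ll q^{m+1}\et|v\vec\alpha|\ll q^{-m-1+1/16}.
\]
Finally $\det(N)$ divides $f(v)$, because $N$ commutes with $\Lambda_0$. So
$x_k$ is exceptional for infinitely many $k$, a contradiction.
\end{proof}

\begin{definition}
A \emph{condition} is a quadruple $(c,e,n,B)$ with $c>0$, $n\ge3$ odd,
$B\ge2^{12}$, and $e$ a non-zero integer with $-(n-1)/2\le e\le1$. A sequence
of successors \emph{satisfies} it if $\cL_{c,e}$ is $(n,B)$-good. An
admissible matrix $\Lambda$ \emph{satisfies} it if $\bZ^2g_{c,e}(\Lambda)$ is
$(n,B)$-good.
\end{definition}

\begin{theorem}\label{thm:real}
Let $\cC$ be a finite set of conditions and let $\Omega\subset\bR$ be open.
Suppose that, in the line of some polynomial, the admissible matrices
$\Lambda$ which satisfy $\cC$ and have $b(\Lambda)\in\Omega$ form a set of
positive measure. Then $Q$ has a sequence of successors which satisfies
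$\cC$ and has its limit root in $\Omega$.
\end{theorem}

\begin{proof}
Choose $\Lambda_0+xI$ in this set so that $x$ is irrational and the
conclusion of Lemma \ref{lem:conv} holds for each pair $(e,n)$ occurring in
$\cC$. By Lemma \ref{lem:semi}, the rational matrix $\Lambda_0+x_kI$ belongs
to the same set for large $k$. We conclude by Proposition \ref{prop:limit}.
\end{proof}

\section{Prescribing the limit lattices}

We now apply Theorem \ref{thm:real} to the line of a successor of $Q$. For
a suitable size of the parameter, this shears one limit lattice by an
arbitrary amount while hardly moving those of larger exponent $e$.

\begin{proposition}\label{prop:add}
Let $j\ge1$, let $\cC$ be a finite set of conditions with exponents $e>-j$,
and let $\Omega\subset\bR$ be open. Suppose that $Q$ has a sequence of
successors which satisfies $\cC$ and has its limit root in $\Omega$. Then
this remains true after adding to $\cC$ any one condition
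$(c_0,-j,n_0,B_0)$.
\end{proposition}

\begin{proof}
Let $R=R_k$ be a term of the given sequence, with roots $(\beta,\beta')$, and
put $Y=X(R)$, $A=A(R)$ and $D=D(R)$. Let $s$ vary in a compact interval
$J\subset(0,\infty)$, to be chosen below, and put $\rho=sY^{2+2/j}$. For
large $k$, define $\Lambda$ by
\[
 \Lambda\vec\beta=\tau D\,\vec\beta\et
 \Lambda\vec\beta'=\rho^{-1}\tau D\,\vec\beta',
 \quad\text{where}\quad\tau=\rho/(\rho-1).
\]
Its eigenvalues differ by $D$, so $F_\Lambda=\pm R$ with a sign independent
of $s$, and $s\mapsto\Lambda$ is a diffeomorphism onto a segment of the line
of $\pm R$. Write
\[
 \vec\alpha=(1-\delta)\vec\beta+\delta\vec\beta'\et
 \vec\alpha'=p\vec\beta+(1-p)\vec\beta'.
\]
Here $|\delta|\asymp Y^{-2}$ by \eqref{eq:succ}, while $p$ tends to a finite
limit different from $1$. Then $\Lambda^{-1}\vec\alpha'$ is proportional to
\[
 \vec b=\delta'\vec\beta+(1-\delta')\vec\beta',\quad\text{where}\quad
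 \delta'=\frac{p}{p+\rho(1-p)}=O(1/\rho).
\]
So, for large $k$ and each $s\in J$, the matrix $\Lambda$ is admissible with
$b\in\Omega$.

Let $(c,e)$ come from one of our conditions, including the new one, and put
$t=cD^e$. Substitution in \eqref{eq:g} gives
$\bZ^2g_{c,e}(\Lambda)=\cL(R,t)\,h$ with
\[
 h=\begin{pmatrix}
 1-\delta & \delta'\rho^{e}At^{-2}\\[2pt]
 \delta\rho^{-e}A^{-1}t^2 & 1-\delta'
 \end{pmatrix}
 \begin{pmatrix}\tau^e&0\\[2pt] 0&\tau^{-e}(A|\alpha-b|)^{-1}\end{pmatrix}.
\]
As $k\to\infty$, the second factor tends to $I$. The upper right entry of
the first factor is $\ll\rho^{e-1}Y^{-2e}\ll Y^{-2}$ because $e\le1$. The
first column of $h$ is proportional to ${}^t(1,\sigma_ks^{-e})$, where
$\sigma_k$ is independent of $s$ and
\[
 |\sigma_k|\asymp Y^{-2-2e/j}.
\]
For the conditions of $\cC$, we have $e>-j$, and so $h\to I$. For the new
one, we may assume, by going to a subsequence, that $\sigma_k$ has a limit
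$\sigma\ne0$. Then $h$ tends to the shear
$(u,z)\mapsto(u+\sigma s^jz,z)$. By Lemma \ref{lem:horo}, we can choose $J$
so that the image of $\cL_{c_0,-j}$ under this shear is $(n_0,B_0)$-good for
a set of $s\in J$ of positive measure. By Proposition \ref{prop:select},
there are arbitrarily large $k$ for which $\Lambda$ satisfies all our
conditions for a set of $s$ of positive measure. Theorem \ref{thm:real}
completes the proof.
\end{proof}

The next definition gathers the conditions required by Proposition
\ref{prop:odd}.

\begin{definition}
A sequence of successors of $Q$ is \emph{$(B,m)$-adapted} if its limit root
$b$ has $1/(2B)<|b-\alpha|<2/B$ and if it satisfies the conditions
\[
 \big(B^{j+1}D(Q)^{-j},\,1,\,2j+1,\,B\big)\qquad(1\le j\le m).
\]
\end{definition}

\begin{proposition}\label{prop:step}
Let $m\ge1$, let $\cC$ be a finite set of conditions with $e=1$, and let
$\Omega\subset\bR$ be open. Suppose that $Q$ has a sequence of successors
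which satisfies $\cC$ and has its limit root in $\Omega$. Then, for each
sufficiently large $C$, it has such a sequence $(R_k)$ in which each $R_k$
has $8A(R_k)\le C$ and admits a $(C,m)$-adapted sequence of successors.
\end{proposition}

\begin{proof}
Let $b_0$ be the given limit root, and put
\[
 \varphi(s,b)=\frac{s(b-\alpha)^2}{s(b-\alpha)-Q(b)}.
\]
For large $C$, we have $C>8/|b_0-\alpha|$ and
$[\alpha-2/C,\alpha+2/C]\subset(0,1)$, and there exists $s_0>0$ with
$|\varphi(s_0,b_0)|=1/C$. Choose a compact interval $J\subset(0,\infty)$
centered at $s_0$, and shrink $\Omega$ around $b_0$, so that $\varphi$ is
defined on $J\times\Omega$ and that
\[
 1/(2C)<|\varphi(s,b)|<2/C\et C>8/|b-\alpha|
\]
on that set. We apply Proposition \ref{prop:add} for $j=1,\dots,m$, in this
order. It provides a sequence of successors $(R_k)$ with limit root
$b\in\Omega$ which satisfies $\cC$ and the conditions
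\begin{equation}\label{eq:prep}
 (s_0C^{j+1},\,-j,\,2j+1,\,C)\qquad(1\le j\le m).
\end{equation}
For large $k$, we have $8A(R_k)\le C$.

We now reverse the roles, and look in the line of $Q$ for matrices which are
admissible for $R=R_k$. Let $(\beta,\beta')$ be the roots of $R$. A matrix
$\Lambda$ with $F_\Lambda=Q$ is given by
\[
 \Lambda\vec\beta=s\vec\beta+\mu\vec\beta',\qquad
 \Lambda\vec\beta'=\mu'\vec\beta+s'\vec\beta',
\]
where $\mu=Q(\beta)/(\beta-\beta')$ and $\mu'=Q(\beta')/(\beta'-\beta)$. We
use $s$ as a parameter on this line, and let it vary in $J$. We have
$\Lambda(s\vec\beta'-\mu'\vec\beta)=\det(\Lambda)\vec\beta'$. Thus, apart from
at most two values of $s$ where $\Lambda$ is singular,
$\Lambda^{-1}\vec\beta'$ is proportional to $\vec b_+$ with
\[
 b_+-\beta=s(\beta'-\beta)/(s-\mu').
\]
This tends to $\varphi(s,b)$ uniformly on $J$. So, for large $k$, these
matrices are admissible for $R$, with $1/(2C)<|b_+-\beta|<2/C$.

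Let $1\le j\le m$, and put $c=C^{j+1}D(R)^{-j}$ and $t=cs_0$. With $R$ in
place of $Q$, formula \eqref{eq:g} becomes
\[
 g_{c,1}(\Lambda)=\Big(c(s\vec\beta+\mu\vec\beta'),\
 \pm\frac{A(R)}{cs}\,\vec\beta'\Big),
\]
where the sign is that of $s-\mu'$, which is constant for $s\in J$ and large
$k$. Therefore
\[
 \bZ^2g_{c,1}(\Lambda)=\cL(R,t)
 \begin{pmatrix}s/s_0&0\\ c\mu t/A(R)&\pm s_0/s\end{pmatrix}.
\]
The lower left entry is independent of $s$ and tends to $0$. By
\eqref{eq:prep}, the lattices $\cL(R,t)$ converge regularly to a
$(2j+1,C)$-good lattice. By Lemma \ref{lem:semi}, the image of the latter
under $\mathrm{diag}(s/s_0,\pm s_0/s)$ remains good for all $s$ close to
$s_0$. So Proposition \ref{prop:select} applies, with all $m_i=-1$. For
infinitely many $k$, it provides a set of $s$ of positive measure on which
$\Lambda$ satisfies the $m$ conditions $(c,1,2j+1,C)$ relative to $R_k$. By
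Theorem \ref{thm:real}, these $R_k$ admit $(C,m)$-adapted sequences of
successors. They form the required subsequence.
\end{proof}

For even degrees, the following simpler statement suffices.

\begin{proposition}\label{prop:stepeven}
Suppose that $Q$ is linked with an irreducible quadratic polynomial. For a
dense set of $b\in(0,1)\setminus\{\alpha\}$, there are marked polynomials
$R_k$ linked with $Q$, with $X(R_k)\to\infty$ and roots tending to
$(\alpha,b)$, each of which satisfies \eqref{eq:dio}.
\end{proposition}

\begin{proof}
For a dense set of $b$, Proposition \ref{prop:limit} provides a sequence of
successors $(S_k)$ with limit root $b$. Consider $R=S_k+rQ$ for an integer
$r$ with $0\le r\le X(S_k)^{3/4}$. For large $k$, it is linked with $Q$, its
leading coefficient $a$ has absolute value $Y\sim X(S_k)$, and its roots
$(\beta,\beta')$ tend to $(\alpha,b)$. By \eqref{eq:res}, we have
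$a\beta=a\alpha+O(1/Y)$. Since $X(Q)\alpha$ has bounded partial quotients,
any $N$ consecutive multiples of it are $O(1/N)$-dense modulo $1$. So we can
choose $r$ such that
\[
 \dist(a\beta-\phi,\bZ)\ll Y^{-3/4},\quad\text{where}\quad\phi=(1+\sqrt5)/2.
\]
Then the algebraic integer $a\beta$ is not in $\bZ$, and so $R$ is
irreducible. As $\dist(q\phi,\bZ)\ge1/(3q)$, we get
$\dist(qY\beta,\bZ)\ge1/(4q)$ for $1\le q\le Y^{1/3}$, when $k$ is large. For
$q>Y^{1/3}$, the inequality $|p+qY\beta|\,|p+qY\beta'|\ge1$, valid for each
$p\in\bZ$, gives $\dist(qY\beta,\bZ)\ge1/(2qY)\ge1/(2q^4)$.
\end{proof}

\section{The main result}

\begin{theorem}\label{thm:main}
There exists a transcendental real number $\xi$ such that, for each odd
integer $n\ge3$, we have
\[
 H(\gamma)^{n+1}\,|\xi-\gamma|\longrightarrow\infty
\]
as $\gamma$ runs through the algebraic numbers of degree $n$ and
$H(\gamma)\to\infty$. There also exists a transcendental real number with the
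same property for each even integer $n\ge4$.
\end{theorem}

\begin{proof}
In each case, we construct marked polynomials $Q_0,Q_1,\dots$, each linked
with the next, and real numbers $B_i\ge i$ for $i\ge1$. Writing
$(\alpha_i,\alpha_i')$ for the roots of $Q_i$ and $X_i=X(Q_i)$, we require that
\begin{equation}\label{eq:fast}
 X_{i+1}\ge X_i^{i+2}\et|\alpha_{i+1}-\alpha_i|\le X_i^{-i-2}\qquad(i\ge0),
\end{equation}
\begin{equation}\label{eq:Bi}
 8A(Q_i)\le B_i\le X_i\et
 \frac1{2B_i}\le|\alpha_{i+1}-\alpha'_{i+1}|\le\frac2{B_i}\qquad(i\ge1).
\end{equation}
We start with $Q_0=5T^2-5T+1$. It is linked with the irreducible polynomial
$2Q_0+T^2$ and so, by Proposition \ref{prop:limit}, it has a sequence of
successors.

\emph{Odd degrees.} Suppose that $Q_i$ has been chosen together with a
sequence of successors which, if $i\ge1$, is $(B_i,i)$-adapted. We apply
Proposition \ref{prop:step} with $m=i+1$ and a large $C=B_{i+1}$. For $\cC$
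and $\Omega$, we take the conditions and the open set which express that a
sequence is $(B_i,i)$-adapted, or $\cC=\emptyset$ and $\Omega=\bR$ if $i=0$.
Let $Q_{i+1}$ be a sufficiently remote term of the resulting sequence. Then
the requirements on $Q_{i+1}$ in \eqref{eq:fast} and \eqref{eq:Bi} are met,
and $Q_{i+1}$ has a $(B_{i+1},i+1)$-adapted sequence of successors, so the
construction continues. By Lemma \ref{lem:semi}, we may also assume that
\[
 \cL\big(Q_{i+1},\,B_i^{j+1}D(Q_i)^{-j}D(Q_{i+1})\big)
\]
is $(2j+1,B_i)$-good for $1\le j\le i$. We put $K_i=B_i^{1/3}$.

\emph{Even degrees.} Here $Q_{i+1}$ is a sufficiently remote term of a
sequence provided by Proposition \ref{prop:stepeven} for $Q=Q_i$. Along such
a sequence, the roots tend to distinct points of $(0,1)$ while the leading
coefficient tends to infinity in absolute value. So, when choosing $Q_i$
with $i\ge1$, we can ensure that there is a point $b_i\in(0,1)$ with
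\[
 |Q_i(b_i)|=2i\et B_i:=|b_i-\alpha_i|^{-1}\ge\max\{8A(Q_i),(3i)^i\}.
\]
The first equality implies that $B_i\le X_i$. At the next step, we take $b$
close enough to $b_i$. Then \eqref{eq:fast} and \eqref{eq:Bi} hold, $Q_{i+1}$
satisfies \eqref{eq:dio}, and $i\le|Q_i(\alpha'_{i+1})|\le3i$. We put $K_i=i$.

\emph{Conclusion.} In both cases, \eqref{eq:fast} shows that the numbers
$\alpha_i$ are distinct and converge to a real number $\xi$ with
$|\xi-\alpha_i|\le X_i^{-i}$. By Liouville's inequality, $\xi$ is
transcendental. Fix $n\ge3$ of the appropriate parity. Let $\gamma$ be an
algebraic number of degree $n$ and of large height $H$, and let $i$ be the
index with $X_i^3\le H<X_{i+1}^3$. As $i$ is large, the hypotheses
\eqref{eq:hyp} hold for $Q=Q_i$, $R=Q_{i+1}$ and $B=B_i$. So Proposition
\ref{prop:odd} or Proposition \ref{prop:even} gives
\[
 |\alpha_{i+1}-\gamma|\ge c_nK_iH^{-n-1},
\]
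with $c_n>0$ depending only on $n$. On the other hand, we have
$|\xi-\alpha_{i+1}|\le X_{i+1}^{-i-1}\le H^{-n-1}$. Hence
$H^{n+1}|\xi-\gamma|\ge c_nK_i-1$, which tends to infinity with $H$.
\end{proof}

At each step of the construction, infinitely many choices are available, and
the later corrections can be made as small as we wish. So there are
uncountably many numbers of each of the two kinds. As both properties are
preserved under the action of $\GL_2(\bQ)$, these numbers are dense in $\bR$.
Together with the theorems of Dirichlet and Schleischitz recalled in the
introduction, Theorem \ref{thm:main} shows that $\nu_n$ is finite on all
transcendental real numbers if and only if $n\le2$.

\begin{lastremark}
The proof gives no useful rate of growth for $H(\gamma)^{n+1}|\xi-\gamma|$,
because it relies on solutions of Pell equations and on their orders modulo
large integers. It would be interesting to know whether, for some
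transcendental $\xi$, the product $H(\gamma)^4|\xi-\gamma|$ can grow like a
power of $H(\gamma)$ over the cubic numbers $\gamma$. Moreover, our two
constructions cannot be merged. In the odd case, $B_i$ is at most a small
power of $X_i$, whereas in the even case it is nearly as large as $X_i$. We
do not know whether $\nu_3(\xi)$ and $\nu_4(\xi)$ can both be infinite.
\end{lastremark}

\end{document}
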